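\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}

\title{Enhancements with Diverging Arms Lower the\\ Critical Probability on Cayley Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Enhancement arguments are the standard way to prove that two percolation models have different critical points. They rely on rerouting two open paths near a pivotal vertex without letting them touch, a step that has been justified only for particular graphs or particular enhancements. We determine which local enhancements lower the critical probability of site percolation on an arbitrary one-ended unimodular quasi-transitive graph, and hence on any Cayley graph of a one-ended group. An enhancement does so at every positive density if and only if it can join two open rays that diverge from each other. For bond percolation, we deduce that the Aizenman--Grimmett theorem holds in its original form on every one-ended quasi-transitive graph. The main tool is an average-case local interchange lemma: near criticality, the pivotal vertices at which rerouting fails make up a small fraction of all pivotal vertices, even when the graph grows exponentially.
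\end{abstract}

\section{Introduction}

In site percolation, each vertex of an infinite graph $G$ is open with probability $p$, independently of the others. Infinite open clusters appear at a critical probability $p_c$. Giving the model extra connections cannot raise $p_c$, but it is often hard to tell whether $p_c$ actually drops.

Aizenman and Grimmett~\cite{AG} proposed a general answer. They call a local rule \emph{essential} if applying it once can create a doubly infinite open path in a configuration that had none, and they argued that every essential rule lowers $p_c$. Balister, Bollob\'as and Riordan~\cite{BBR} found that the rerouting lemma in this argument is false. They repaired it for a few lattices and left the general case open. Meanwhile, following Benjamini and Schramm~\cite{BS}, percolation has come to be studied on arbitrary transitive graphs. There, strict inequalities have been proved one enhancement at a time, each with its own geometric construction. This paper gives a criterion that covers all enhancements at once.

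\subsection{Enhanced Percolation}

Let $G=(V,E)$ be infinite, connected and locally finite, and let $\Gamma$ be a group of automorphisms with finitely many orbits on $V$. Such a graph is called \emph{quasi-transitive}. It is \emph{one-ended} if deleting any finite set leaves exactly one infinite component. It is \emph{unimodular} if its automorphism group is. All Cayley graphs and all amenable quasi-transitive graphs are unimodular.

An \emph{enhancement} is a set $\A$ of \emph{rules} on which $\Gamma$ acts with finitely many orbits. Each rule $a$ has a finite nonempty \emph{window} $W_a\subseteq V$, and each vertex lies in finitely many windows. Given the set $\omega\subseteq V$ of open vertices, the rule outputs a graph $F_a(\omega)$ whose vertices lie in $W_a$ and which depends only on $\omega\cap W_a$. Windows and outputs commute with the action of $\Gamma$. The output may contain edges that are not in $E$, and it need not be monotone in $\omega$.

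For a set $\alpha\subseteq\A$ of \emph{active} rules, the \emph{enhanced graph} $G(\omega,\alpha)$ has vertex set $\omega\cup\bigcup_{a\in\alpha}V(F_a(\omega))$. Its edges are the edges of $G$ between these vertices, together with the edges of $F_a(\omega)$ for $a\in\alpha$. Thus $G(\omega,\emptyset)$ is the induced subgraph $G[\omega]$. We take $\omega$ and $\alpha$ to be independent Bernoulli subsets with densities $p$ and $s$. We say that $(p,s)$ \emph{percolates} if $G(\omega,\alpha)$ has an infinite cluster with positive probability.

\subsection{Separable Enhancements and Our Result}

The question we study is the following.
\begin{quote}
On a general quasi-transitive graph, which enhancements produce percolation below $p_c$, however small their density $s$?
\end{quote}
The answer depends on how the two ends of the newly created path behave. A \emph{ray} is a one-way infinite self-avoiding path in $G$.

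\begin{definition}[Separable Enhancement]
A \emph{witness} consists of a set $\omega$, a finite set $\alpha$, and two rays that lie in different clusters of $G[\omega]$ but in the same cluster of $G(\omega,\alpha)$. The rays \emph{diverge} if the distance between their parts outside a ball tends to infinity as the ball grows. An enhancement is \emph{separable} if it has a witness with diverging rays.
\end{definition}

\paragraph{Main Result.} Separability is both sufficient and necessary.

\begin{theorem}\label{thm:main}
Let $G$ be a one-ended unimodular quasi-transitive graph, and consider any enhancement of site percolation on $G$.
\begin{enumerate}
\item[(a)] If it is separable, then for every $s>0$ there is $\zeta>0$ such that $(p,s)$ percolates for all $p\in[p_c-\zeta,p_c]$.
\item[(b)] If it is not separable, then there is $s_0>0$ such that $(p,s)$ does not percolate for any $p<p_c$ and $s\le s_0$.
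\end{enumerate}
\end{theorem}

To our knowledge, no criterion valid for all enhancements was known on any one-ended graph of exponential growth. Periodic lattices are covered too, and on $\Z^d$ every essential enhancement is separable by a lemma in~\cite{BBR}. Our concern, however, is with general graphs, which have no coordinates and whose balls may grow exponentially.

In bond percolation the rules read and open edges of $G$. Here we need neither unimodularity nor a condition on the rays.

\begin{theorem}\label{thm:bond}
On every one-ended quasi-transitive graph, every essential enhancement of bond percolation satisfies the conclusion of Theorem~\ref{thm:main}(a).
\end{theorem}

Separability is usually easy to check, as the next statement illustrates. Recall that a group is \emph{bi-orderable} if it has a total order invariant under multiplication on both sides. One-ended examples include $F_2\times\Z$, $\Z\wr\Z$, and the fundamental groups of closed orientable surfaces of positive genus.

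\begin{corollary}\label{cor:cayley}
Let $G$ be a Cayley graph of a one-ended finitely generated group.
\begin{enumerate}
\item[(a)] If the group is bi-orderable, then adding any new generator strictly lowers the site critical probability.
\item[(b)] The site critical probability of the graph that joins all pairs at $G$-distance at most $k$ is strictly decreasing in $k$.
\end{enumerate}
\end{corollary}

\paragraph{Technical Contribution.} We start from the method by which Chen, Munagala and Sankar~\cite{CMS} proved separation fairness for random partitions of a grid. They show that a red and a blue connected set can always be rearranged inside a bounded neighborhood so as to produce a desired local picture. The rearrangement is a bounded-to-one map, so it compares probabilities. The enhancement problem has the same form. A pivotal vertex has a red arm to the origin and a green arm to a distant boundary. We wish to rearrange the arms locally so that a rule becomes pivotal.

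In~\cite{CMS} and~\cite{BBR}, the rearrangement is found for every configuration by a case analysis. This is not available on a general graph, where the arms may run side by side so that every exit from one touches the other. We therefore prove interchangeability on average, in two steps.

First, the rearrangement exists whenever the arms enter some ball at distant points (Theorem~\ref{thm:switch}). This uses a coarse version of Menger's theorem.

Second, if there is no such ball nearby, then the arms pass together through a long sequence of small balls, which we call gates. We show that this is rare (Theorem~\ref{thm:tight}) by using a bounded-to-one map again. Opening a small fraction of the gates can be done in exponentially many ways. The chosen gates can be recovered afterwards, since they are the only places where red meets green.

This gains an exponential factor in the number of gates. On a graph of exponential growth that is not yet enough, because a sequence of gates has exponentially many possible endpoints. We close the gap using criticality. At $p_c$, short open paths reach only subexponentially many vertices in expectation, and few consecutive gates can be joined by long paths.

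\subsection{Related Work}

\paragraph{Enhancements on Lattices.} The comparison of two kinds of pivotal events, and the device of switching off nearby rules, are due to Aizenman and Grimmett~\cite{AG}; see also Menshikov~\cite{Men}. Balister, Bollob\'as and Riordan~\cite{BBR} prove the site result for $\Z^2$ and $\Z^3$. They outline it for the triangular lattice and for bond percolation on $\Z^d$. Like them, we study the first entries of the arms into balls of the graph metric.

\paragraph{Strict Inequalities on General Graphs.} Martineau and Severo~\cite{MS} prove strict monotonicity of $p_c$ under covering maps, using one specific enhancement designed for that purpose. Liu, Xiang and Zou~\cite{LXZ} treat an inhomogeneous version. Grimmett and Li~\cite{GL} give a necessary and sufficient condition for one enhancement of site percolation on one-ended quasi-transitive planar graphs, namely adding the diagonals of all faces. Their surgery relies on planarity. The Aizenman--Grimmett principle is also invoked on general quasi-transitive graphs, for example in~\cite{BFO}.

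\paragraph{Tools.} Gaining an exponential factor by modifying a small fraction of many available places goes back to Kesten's pattern theorem~\cite{Kes}. Our rerouting of rays is a non-touching analogue of the weak linking lemma of Bowler et al.~\cite{Bow}. Appendix~\ref{app:H} repeats an argument of Hutchcroft~\cite{Hut} for site percolation.

\section{Preliminaries}

Throughout, $G$ is one-ended and quasi-transitive. We write $d$ for its graph distance, and $B(x,t)$ and $S(x,t)$ for balls and spheres. Two sets \emph{touch} if they intersect or are adjacent. By enlarging the windows, we may assume that each is connected in $G$. We write $\Pr_p$ for ordinary site percolation. By compactness, $G$ contains a doubly infinite geodesic.

\subsection{Known Results}

We use the Harris and BK inequalities~\cite{Gri} and two further facts about site percolation. First, $0<p_c<1$, since $G$ has bounded degrees and superlinear growth~\cite{DGRSY}. Second, for $p<p_c$,
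\[
\chi(p):=\max_x\sum_y \Pr\nolimits_p[x\leftrightarrow y]<\infty
\]
by~\cite{AV}. We also need a result on finite graphs, proved with a different constant in~\cite{GP}.

\begin{theorem}[Albrechtsen, Huynh, Jacobs, Knappe and Wollan~\cite{AHJKW}]\label{thm:menger}
Let $X,Y$ be vertex sets in a finite graph, and let $k\ge1$. Either there are two $X$--$Y$ paths at distance at least $k$ from each other, or some ball of radius $129k$ meets every $X$--$Y$ path.
\end{theorem}

We apply this with $k=2$, which gives either two non-touching paths or a ball of radius $258$. Accordingly, call a witness \emph{wide} if the parts of its rays outside some ball are at distance more than $516$. A witness with diverging rays is wide.

Unimodularity enters only through the following property, which we verify in Appendix~\ref{app:H}.
\begin{quote}
\textbf{(H)} Either $G$ has subexponential growth, or site percolation on $G$ at $p_c$ has no infinite cluster almost surely.
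\end{quote}
We prove Theorem~\ref{thm:main}(a) for every one-ended quasi-transitive graph satisfying (H). We prove part (b) for every one-ended quasi-transitive graph.

\subsection{Influences}

Fix a vertex $o$ and a radius $\ell$, and let $T=V\setminus B(o,\ell)$. The vertices of $\{o\}\cup T$ are the \emph{terminals}. Let $f(\omega,\alpha)$ indicate that $G(\omega,\alpha)$ contains a path from $o$ to $T$, and let $\Theta(p,s)$ be its expectation. The function $f$ depends on finitely many variables and is increasing in $\alpha$.

For a finite set $X$ of variables (vertices or rules), let $\Inf(X)$ be the probability that $f$ is not constant as the variables in $X$ vary and the others stay fixed. Put
\[
N=\sum_{v\in V}\Inf(v),\qquad N'=\sum_{a\in\A}\Inf(a).
\]
Differentiating the product measure gives $|\partial_p\Theta|\le N$ and $\partial_s\Theta=N'$.

Fix $c>0$ with $c<p_c<1-c$, and suppose that $p,s\in[c,1-c]$. The letter $C$ denotes constants that may depend on $G$, the enhancement and $c$, but not on $\ell$, $p$ or $s$. For a finite set $Y$ of rules, let $f^Y(\omega,\alpha)=f(\omega,\alpha\setminus Y)$, and let $\Inf^Y$ denote influences for $f^Y$.

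\begin{lemma}\label{lem:local}
For finite sets $X$ of variables, $U$ of vertices and $Y$ of rules,
\[
\Inf(X)\le c^{-|X|}\sum_{u\in X}\Inf(u),\qquad
|\Inf(U)-\Inf^Y(U)|\le c^{-|U|-|Y|}\sum_{a\in Y}\Inf(a).
\]
\end{lemma}
\begin{proof}
If $f$ is not constant on $X$, then it takes different values on two assignments to $X$ that differ in one variable. Each assignment has probability at least $c^{|X|}$. This proves the first bound.

If exactly one of $f$ and $f^Y$ is constant on $U$, then $f\ne f^Y$ for some assignment to $U$. This event has probability at most $c^{-|U|}\Pr[f\neq f^Y]\le c^{-|U|}\Inf(Y)$. Now apply the first bound to $Y$.
\end{proof}

\section{Separable Enhancements Lower the Threshold}\label{sec:main}

We now prove Theorem~\ref{thm:main}(a). We first state the two results that drive the argument, postponing their proofs to Sections~\ref{sec:switch} and~\ref{sec:tight}. We then use them to bound $N$ in terms of $N'$.

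\subsection{Switches and Tight Configurations}

\begin{definition}[Switch]
Let $x,y\in S(z,t)$. A \emph{switch} for $x,y$ in $B(z,t)$ is a pair $(\xi,\alpha)$ such that
\begin{enumerate}
\item $\{x,y\}\subseteq\xi\subseteq B(z,t-1)\cup\{x,y\}$, and the windows of $\alpha$ lie in $B(z,t-1)$;
\item $x$ and $y$ are in different clusters of $G[\xi]$, but in the same cluster of $G(\xi,\alpha)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:switch}
Suppose that the enhancement has a wide witness. Then it is separable. Moreover, there is $D\ge1$ such that, for all $z$ and $t$, any $x,y\in S(z,t)$ with $d(x,y)>D$ have a switch in $B(z,t)$.
\end{theorem}

Fix this $D$, and set
\[
K=3D,\qquad b=\max_x|B(x,2D)|,\qquad \beta=\max_x|B(x,3K)|.
\]
Given a radius $R$, call $v$ \emph{far} if $B=B(v,R)$ contains no terminal. For such $v$, let $Y_v$ be the set of rules whose windows meet $B$. Switch off these rules, and fix all remaining variables other than $\eta=\omega\cap B$. What is left is ordinary site percolation on $B$, attached to a fixed graph outside $B$. Every edge at a vertex of $B$ is an edge of $G$. The next two definitions refer to this setting, and we regard the vertices present outside $B$ as open.

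\begin{definition}[Entries and Pivotal Balls]
For a ball $U\subseteq B$, let $\Out(U)$ be the set of vertices joined to a terminal by an open path that avoids $U$. Such a vertex is \emph{red} if the terminal can be taken to be $o$, and \emph{green} if it can be taken in $T$. An \emph{entry} of $U$ is an open vertex of $U$ with a neighbor in $\Out(U)$, and it has the color of that neighbor. The ball $U$ is \emph{pivotal} if no vertex of $\Out(U)$ has both colors and both colors are adjacent to $U$.
\end{definition}

Entries lie on the boundary sphere of $U$. If $U$ is pivotal, then $f^{Y_v}$ is not constant on $U$. For $U=\{v\}$, the converse holds as well.

\begin{definition}[Loose and Tight]
Suppose that $v$ is closed and pivotal in $\eta$. We call $\eta$ \emph{loose} if some ball $B(z,K)\subseteq B$ has a red entry and a green entry at distance more than $D$. Otherwise we call $\eta$ \emph{tight}.
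\end{definition}

\begin{theorem}\label{thm:tight}
Assume (H). There is $p_+\in(p_c,1-c]$ with the following property. For every $\varepsilon>0$ there are a radius $R$ and weights $\kappa(v,w)\ge0$, which vanish unless $d(v,w)\le R-2D$, such that $\sum_v\kappa(v,w)\le\varepsilon$ for all $w$, and
\[
\Pr[\eta\text{ is tight}]\le\sum_w\kappa(v,w)\Pr[B(w,2D)\text{ is pivotal}].
\]
This holds for all $\ell$, all $p\in[c,p_+]$, every far $v$, and every way of fixing the other variables.
\end{theorem}

\subsection{Theorems~\ref{thm:switch} and~\ref{thm:tight} imply Theorem~\ref{thm:main}(a)}

\begin{claim}\label{claim:diff}
For $p\in[c,p_+]$ and $s\in[c,1-c]$, we have $N\le C(N'+\Theta)$.
\end{claim}
\begin{proof}
Apply Theorem~\ref{thm:tight} with $\varepsilon=c^{b+1}/(2b)$, which fixes $R$. Let $J_v$ be the sum of $\Inf(a)$ over the rules whose windows meet $B(v,R+1)$. Then $\sum_vJ_v\le CN'$. We bound $\Inf(v)$ separately for three kinds of vertices.

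\emph{Far vertices.} By Lemma~\ref{lem:local}, and since $v$ is closed with probability at least $c$,
\[
\Inf(v)\le \Inf^{Y_v}(v)+CJ_v\le c^{-1}\big(\Pr[\text{loose}]+\Pr[\text{tight}]\big)+CJ_v.
\]
Here the probabilities also average over the variables that we fixed.

Suppose that $\eta$ is loose, with a red entry $x$ and a green entry $y$ of $B(z,K)$ at distance more than $D$. Let $(\xi,\alpha_0)$ be a switch for them, and replace $\eta\cap B(z,K)$ by $\xi$. Only $x$ and $y$ are now open on $S(z,K)$. In $\eta$ there was no open path from $o$ to $T$. Hence no path outside the ball joins a point of $\{o,x\}$ to a point of $T\cup\{y\}$. So in the new configuration, $f=0$ when no rule of $Y_v$ is active, and $f=1$ when exactly the rules of $\alpha_0\subseteq Y_v$ are active among them. The new state of $B$ has probability at least $c^{|B|}$. Therefore
\[
\Pr[\text{loose}]\le c^{-|B|}\Inf(Y_v)\le CJ_v.
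\]
By Theorem~\ref{thm:tight} and Lemma~\ref{lem:local},
\[
\Pr[\text{tight}]\le\sum_w\kappa(v,w)\Inf^{Y_v}(B(w,2D))\le\sum_w\kappa(v,w)\Inf(B(w,2D))+CJ_v.
\]
Lemma~\ref{lem:local} also gives $\sum_w\Inf(B(w,2D))\le bc^{-b}N$. Summing over far vertices,
\[
\sum_{v\text{ far}}\Inf(v)\le c^{-1}\varepsilon\, b\,c^{-b}N+CN'=\tfrac12N+CN'.
\]

\emph{Vertices of $B(o,R)$.} There are at most $C$ of these. Each has $\Inf(v)\le\Theta/c$, since $f=1$ for one of the two states of an influential vertex.

\emph{The remaining vertices.} Here $v\neq o$ and $d(v,T)\le R$. Let $Y$ be the set of rules whose windows meet $B(v,R+1)$, and switch them off. Suppose that the state of $v$ affects $f^Y$. With $v$ closed, the cluster of $o$ misses $T$ and is adjacent to $v$. Close all vertices of $B(v,R+1)$ outside this cluster, and then open a shortest path from $v$ to $T$. The cluster of $o$ gains only the vertices of this path.

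So we have reached the event $E_v$ that the cluster of $o$ meets $T$, and does so only inside $B(v,R)$. We changed a bounded number of variables, so $\Inf^Y(v)\le C\Pr[E_v]$. Hence $\Inf(v)\le C\Pr[E_v]+CJ_v$. At most $C$ of the events $E_v$ can occur together, and each implies $f=1$. Thus $\sum_v\Pr[E_v]\le C\Theta$.

Adding the three bounds gives $N\le\frac12N+C(N'+\Theta)$. Since $N$ is finite, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By monotonicity in $s$, we may assume that $s\le\frac12$. Take $c<\frac12\min\{s,p_c,1-p_c\}$, let $C$ be the constant in Claim~\ref{claim:diff}, and put $\zeta=\min\{s/(4C),\,p_+-p_c,\,p_c/2\}$.

Given $p\in[p_c-\zeta,p_c]$, move linearly from $(p_c+\zeta,s/2)$ to $(p,s)$ in unit time. Along this segment,
\[
\frac{d\Theta}{dt}\ge\frac s2N'-2\zeta N\ge\Big(\frac s2-2\zeta C\Big)N'-2\zeta C\,\Theta\ge-\Theta.
\]
Hence $\Theta(p,s)\ge e^{-1}\Theta(p_c+\zeta,s/2)\ge e^{-1}\Pr_{p_c+\zeta}[o\leftrightarrow\infty]$. The last quantity is positive and does not depend on $\ell$. Letting $\ell\to\infty$ completes the proof.
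\end{proof}

\section{Existence of Switches: Proof of Theorem~\ref{thm:switch}}\label{sec:switch}

We first attach the witness to a geodesic. We then find room for a long geodesic segment between the two given points.

\begin{lemma}\label{lem:link}
Suppose that there is a wide witness. Let $\pi:\Z\to V$ be a doubly infinite geodesic, and let $q=\pi(0)$. For some $M$, the vertices $\pi(M),\pi(-M)$ have a switch in $B(q,M)$.
\end{lemma}
\begin{proof}
Let the witness be $(\omega,\alpha,R_1,R_2)$, and let $P$ be a path from $R_1$ to $R_2$ in $G(\omega,\alpha)$. Choose a ball $X$ around $q$ that contains $P$ and the windows of $\alpha$, and outside which the rays are at distance more than $516$. Let $\mathcal C_i$ be the cluster of $R_i$ in $G[\omega]$. Choose a finite set $\Omega$ with $\omega\cap X\subseteq\Omega\subseteq\omega$ such that $\Omega\cap\mathcal C_1$ and $\Omega\cap\mathcal C_2$ are each connected.

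Let $u_i$ be the last vertex of $R_i$ that touches $\Omega$, and let $R_i'$ be the tail of $R_i$ starting at $u_i$. Then $R_i'$ avoids $\Omega$, and so it avoids $X$. The neighbors of $u_i$ in $\Omega$ all lie in $\mathcal C_i$. Let $H$ be the subgraph of $G$ induced on $u_1$, $u_2$, and the vertices outside $X$ that do not touch $\Omega$.

Suppose that $P_1,P_2$ are non-touching paths in $H$ starting at $u_1,u_2$. Put $\xi=\Omega\cup P_1\cup P_2$. The cluster of $P_i$ in $G[\xi]$ is $P_i\cup(\Omega\cap\mathcal C_i)$, so these two clusters are different. Since $\xi$ agrees with $\omega$ on $X$, the path $P$ joins them in $G(\xi,\alpha)$. It remains to find such paths that end at $\pi(\pm M)$ and otherwise stay in $B(q,M-1)$.

Choose $r\ge516$ such that $B(q,r)$ contains $X$ and every vertex that touches $\Omega$. The rays $\pi^\pm=\{\pi(\pm j):j>r\}$ are at distance more than $516$ from each other. For each $i$ and each sign, one-endedness gives a path from $R_i'$ to $\pi^\pm$ outside $B(q,r)$. Applied to a larger ball, it gives a second such path at distance more than $516$ from the first.

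Choose $M$ so that $B(q,M-1)$ contains these eight paths, together with the initial segments of $R_1',R_2'$ that lead to them. Let $H_M$ be the subgraph of $H$ induced on its vertices in $B(q,M-1)\cup\{\pi(M),\pi(-M)\}$.

Any ball of radius $258$ misses one of $R_1',R_2'$, and it misses one of $\pi^+,\pi^-$. It also misses one of the two paths joining these two rays. So no such ball meets all paths in $H_M$ from $\{u_1,u_2\}$ to $\{\pi(M),\pi(-M)\}$. Theorem~\ref{thm:menger} provides two of these paths that do not touch in $H_M$. They do not touch in $G$ either, because $H_M$ is an induced subgraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
Adding the vertices $\pi(\pm j)$ with $j>M$ to the switch of Lemma~\ref{lem:link} gives a witness with diverging rays. So the enhancement is separable.

Call a geodesic segment of length $2t$ with midpoint $q$ \emph{good} if its ends have a switch in $B(q,t)$. A geodesic obtained by extending a good segment by one step at each end is again good. Suppose that a vertex $q$ were the midpoint of arbitrarily long bad segments. By K\"onig's lemma, some doubly infinite geodesic through $q$ would have only bad central segments, contradicting Lemma~\ref{lem:link}. There are finitely many orbits, so there is $h\ge1$ such that every geodesic segment of length $2h$ is good. Set $D=40h$.

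Let $x,y\in S(z,t)$ with $d(x,y)>D$. Take geodesics $x=x_0,\dots,x_t=z$ and $y=y_0,\dots,y_t=z$. Let $j$ be the first index with $d(x_j,y_j)\le8h$. Then $d(x_i,y_i)\ge8h-1$ for all $i\le j$. For $i,k\le j$, we have
\[
d(x_i,y_k)\ge|i-k|\qquad\text{and}\qquad d(x_i,y_k)\ge 8h-1-|i-k|.
\]
So the sets $X=\{x_0,\dots,x_j\}$ and $Y=\{y_0,\dots,y_j\}$ are at some distance $g\in[4h,8h]$.

Let $x_i=\sigma_0,\sigma_1,\dots,\sigma_g=y_k$ be a shortest path from $X$ to $Y$. Since $k\le i+g$, we have $40h<i+g+k\le2i+16h$, and so $i>12h$. Put $q=\sigma_{2h}$. The path $\sigma$ and the ball $B(q,h)$ are within distance $8h$ of $x_i$. Hence they lie in $B(z,t-1)$.

Take a switch for $\sigma_h,\sigma_{3h}$ in $B(q,h)$, and add to it the two connected sets
\[
\{x_0,\dots,x_i\}\cup\{\sigma_0,\dots,\sigma_h\}\qquad\text{and}\qquad\{y_0,\dots,y_k\}\cup\{\sigma_{3h},\dots,\sigma_g\}.
\]
By minimality, $d(\sigma_e,X)=e$ and $d(\sigma_e,Y)=g-e$ for all $e$. So the first set is within distance $h$ of $X$, while the second is at distance at least $3h$ from $X$. They therefore do not touch. Apart from $\sigma_h$ and $\sigma_{3h}$, all their vertices are at distance more than $h$ from $q$, so they do not touch $B(q,h-1)$. The result is a switch for $x,y$ in $B(z,t)$.
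\end{proof}

\section{Tight Configurations Are Rare: Proof of Theorem~\ref{thm:tight}}\label{sec:tight}

We work in the setting of Section~\ref{sec:main}. The vertex $v$ is far, and only $\eta\subseteq B=B(v,R)$ is random. Let $n\ge2$ be an integer to be chosen later, and assume that $R\ge K(n+1)$.

\subsection{Gates}

Let $\eta$ be tight. By a fixed rule, choose self-avoiding open paths $\gamma$ from $o$ and $\gamma'$ from $T$, each ending at a neighbor of $v$. They lie in different clusters.

Put $v_0=v$. For $0\le k<n$, let $v_{k+1}$ be the first vertex of $\gamma$ in $B(v_k,K)$. Then $d(v_k,v_{k+1})=K$, and $\gamma$ visits the distinct vertices $v_n,v_{n-1},\dots,v_1$ in this order. For $1\le k\le n$, define
\[
U_k=B(v_k,2D)\ \subseteq\ Q_k=B(v_k,K-1).
\]
We call $U_k$ the $k$th \emph{gate}.

\begin{lemma}\label{lem:gate}
If $0\le j<k\le n$, then every open path from a terminal to $B(v_j,K)$ meets $U_k$.
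\end{lemma}
\begin{proof}
We show by induction on $j$ that all entries of $B(v_j,K)$ lie in $U_{j+1}$. The path $\gamma'$ meets $B(v_j,K)$. This is clear for $j=0$, and for $j\geq1$ it holds because $\gamma'$ meets $U_j$ by induction. So $B(v_j,K)$ has a green entry, as well as the red entry $v_{j+1}$. By tightness, every green entry is within distance $D$ of $v_{j+1}$. Likewise, every red entry is within distance $D$ of a green one. This completes the induction.

Now take a path as in the statement. Its first vertex in $B(v_j,K)$ is an entry, so the path meets $U_{j+1}\subseteq B(v_{j+1},K)$. Repeating this argument, it meets $U_k$.
\end{proof}

\subsection{Opening Gates}

For $I\subseteq\{1,\dots,n-1\}$, let $\eta_I=\eta\cup\bigcup_{k\in I}Q_k$.

\begin{lemma}\label{lem:same}
The set $\Out(U_n)$ is the same in $\eta_I$ as in $\eta$, and it misses $B(v_j,K)$ for all $j<n$. The ball $U_n$ is pivotal in both configurations.
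\end{lemma}
\begin{proof}
In $\eta$, the set $\Out(U_n)$ misses each $B(v_j,K)$ with $j<n$, by Lemma~\ref{lem:gate}. So it touches none of the balls $Q_j$, and opening them does not change it. None of its vertices has both colors, because $\eta$ has no open path from $o$ to $T$. Both colors are adjacent to $U_n$, because $\gamma$ and $\gamma'$ meet $U_n$.
\end{proof}

The next lemma is the central point. The cost of recovering $\eta$ from $\eta_I$ is a constant for each opened ball, and this constant does not depend on $n$.

\begin{lemma}\label{lem:decode}
On pairs with $\eta$ tight and $|I|=t$, the map $(\eta,I)\mapsto\eta_I$ is at most $(\beta2^\beta)^t$-to-one.
\end{lemma}
\begin{proof}
Let $I$ be nonempty, and let $k=\max I$. We first show:
\begin{quote}
$(*)$ Every $\eta_I$-open walk from a terminal to $\bigcup_{j<k}B(v_j,K)$ meets $Q_k$.
\end{quote}
Suppose that such a walk avoids $Q_k$, and stop it at its first vertex in this union. That vertex lies in no $Q_j$ with $j<k$, since its predecessor is outside $B(v_j,K)$. So the stopped walk is $\eta$-open. By Lemma~\ref{lem:gate} it meets $U_k\subseteq Q_k$, a contradiction.

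Call a ball $Q\subseteq B$ of radius $K-1$ a \emph{plug} if it is entirely open in $\eta_I$, and every $\eta_I$-open path from a terminal to a neighbor of $v$ meets it. By $(*)$ with $j=0$, the ball $Q_k$ is a plug.

By a fixed rule, choose an $\eta_I$-open path from $o$ to a neighbor of $v$. Let $y$ be its first vertex that lies in a plug, and let $Q\ni y$ be such a plug. Note that $y$ is determined by $\eta_I$ alone. We claim that $Q$ intersects $Q_k$.

The connected set $Q$ meets both $\gamma$ and $\gamma'$, which lie in different clusters of $\eta$. So $Q$ is not entirely open in $\eta$, and it intersects $Q_j$ for some $j\in I$. If $j=k$, we are done. Otherwise, follow the chosen path to $y$, and continue inside $Q$ to $Q_j$. By $(*)$, this walk meets $Q_k$. It cannot do so before $y$, because $Q_k$ is a plug. So it does so inside $Q$, as claimed.

It follows that $d(y,v_k)\le3K$. Given $\eta_I$, there are thus at most $\beta$ possibilities for $v_k$. There are then at most $2^\beta$ possibilities for $\eta_{I\setminus\{k\}}$, which agrees with $\eta_I$ outside $Q_k$. After $t$ such steps we have recovered $\eta$ and the set $\{v_k:k\in I\}$. Together these determine $I$.
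\end{proof}

We also need to separate what happens behind a pivotal ball from what happens in front of it.

\begin{lemma}\label{lem:behind}
Let $U\subseteq B$ be a ball, and let $\mathcal E$ be an increasing event. Then
\[
\Pr[U\text{ is pivotal and }\eta\setminus\Out(U)\in\mathcal E]\le\Pr[U\text{ is pivotal}]\cdot\Pr\nolimits_p[\mathcal E].
\]
\end{lemma}
\begin{proof}
Condition on $\Out(U)$, which determines whether $U$ is pivotal. The conditioning says only that the vertices of $\Out(U)$ are open and that their other neighbors outside $U$ are closed. All other vertices of $B$ are still independently open with probability $p$. So $\eta\setminus\Out(U)$ is dominated by site percolation of density $p$.
\end{proof}

\subsection{Choice of the Weights}

Fix an integer $\lambda\ge4(\beta2^\beta c^{-\beta})^2$. For a large integer $m>b$, set $n=(\lambda+1)m+1\le(\lambda+2)m$.

For $1\le k\le n-1$, the $k$th \emph{link} is the part of $\gamma$ from $v_{k+1}$ to $v_k$. Given $L\in[K,\infty]$, call a link \emph{long} if it has more than $L$ edges. Let $\mathcal S$ be the set of tight configurations with at most $m$ long links.

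For $\eta\in\mathcal S$, consider the sets $I$ of size $2m$ that contain the indices of all long links. There are at least $\binom{\lambda m}{m}\ge\lambda^m$ of them. Let $\mathcal S'$ be the set of all resulting configurations $\eta_I$. Opening at most $2\beta m$ vertices gives $\Pr[\eta_I]\ge c^{2\beta m}\Pr[\eta]$. By Lemma~\ref{lem:decode},
\[
\lambda^mc^{2\beta m}\Pr[\mathcal S]\le(\beta2^\beta)^{2m}\Pr[\mathcal S'].
\]
By the choice of $\lambda$, this gives
\begin{equation}\label{eq:gain}
\Pr[\mathcal S]\le4^{-m}\Pr[\mathcal S'].
\end{equation}
By Lemma~\ref{lem:same}, every configuration of $\mathcal S'$ has a pivotal ball $B(w,2D)$ with $d(v,w)\le Kn$, namely the one with $w=v_n$. We now treat the two cases of (H). In both, we set $\kappa(v,w)=0$ when $d(v,w)>Kn$.

\paragraph{Case 1: Subexponential growth.} Take $L=\infty$, $p_+=1-c$ and $R=K(n+1)$. Every tight configuration lies in $\mathcal S$. By \eqref{eq:gain}, we may take $\kappa(v,w)=4^{-m}$ for $d(v,w)\le Kn$. Then
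\[
\sum_v\kappa(v,w)\le4^{-m}\max_x|B(x,K(\lambda+2)m)|,
\]
which tends to $0$ as $m\to\infty$.

\paragraph{Case 2: No infinite cluster at $p_c$.} Put $\delta=\frac12(2\beta)^{-(\lambda+2)}$. Choose a finite $L\ge K$ so that, at $p_c$, each vertex is the end of an open self-avoiding path with $L$ vertices with probability less than $\delta$. These probabilities are finitely many polynomials in $p$. So we can choose $p_-<p_c<p_+\le1-c$ such that the same bound holds at $p_+$, and
\[
(p_+/p_-)^{L(\lambda+2)}\le2.
\]
These choices do not depend on $m$. Take $R=K(n+1)+L$.

\emph{Few long links.} Let $\eta_I\in\mathcal S'$. For each $k\in I$, replace the $k$th link by a geodesic from $v_{k+1}$ to $v_k$. This geodesic is open in $\eta_I$, since all its vertices after the first lie in $Q_k$. The other links have at most $L$ edges. So $\eta_I$ contains an open path in $B$ from $v_n$ to $v_1$ with at most $Ln$ vertices.

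Consider the part of this path from its last vertex in $U_n$ onward. It avoids $\Out(U_n)$, because $v_1\notin\Out(U_n)$ by Lemma~\ref{lem:same}. Let $\mathcal E_{v,w}$ be the event that an open path of $G$ with at most $Ln$ vertices joins $B(w,2D)$ to $B(v,K)$. By \eqref{eq:gain} and Lemma~\ref{lem:behind},
\[
\Pr[\mathcal S]\le\sum_w\kappa_1(v,w)\Pr[B(w,2D)\text{ is pivotal}],\qquad \kappa_1(v,w)=4^{-m}\Pr\nolimits_{p_+}[\mathcal E_{v,w}],
\]
where the sum is over $w\in B(v,Kn)$.

Percolation at $p_-$ is obtained from percolation at $p_+$ by keeping each open vertex with probability $p_-/p_+$. A given path with at most $Ln$ vertices survives with probability at least $(p_-/p_+)^{Ln}\ge2^{-m}$. Hence $\Pr_{p_+}[\mathcal E_{v,w}]\le2^m\Pr_{p_-}[\mathcal E_{v,w}]$, and
\[
\sum_v\kappa_1(v,w)\le2^{-m}\,b\,\beta\,\chi(p_-).
\]

\emph{Many long links.} Suppose that $\eta$ is tight and has more than $m$ long links. From each long link, take its last $L$ vertices. These are disjoint open paths in $B$, each ending at the corresponding $v_k$. At most $b$ of them meet $U_n$. The others avoid $\Out(U_n)$, since $v_k\notin\Out(U_n)$.

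Fix the sequence $v=v_0,v_1,\dots,v_n=w$. By the BK inequality, the probability under $\Pr_p$ that $m-b$ of the vertices $v_1,\dots,v_{n-1}$ are the ends of disjoint open paths with $L$ vertices is at most $2^n\delta^{m-b}$. Let $\kappa_2(v,w)$ be $2^n\delta^{m-b}$ times the number of sequences from $v$ to $w$ with $n$ steps of length $K$. By Lemmas~\ref{lem:same} and~\ref{lem:behind},
\[
\Pr[\eta\text{ is tight and }\eta\notin\mathcal S]\le\sum_w\kappa_2(v,w)\Pr[B(w,2D)\text{ is pivotal}].
\]
At most $\beta^n$ such sequences end at a given $w$. Therefore
\[
\sum_v\kappa_2(v,w)\le(2\beta)^n\delta^{m-b}\le2^{-m}\delta^{-b}.
\]

Take $\kappa=\kappa_1+\kappa_2$. For large $m$, we have $\sum_v\kappa(v,w)\le\varepsilon$ for all $w$. This completes the proof of Theorem~\ref{thm:tight}. \qed

\section{Separability Is Necessary: Proof of Theorem~\ref{thm:main}(b)}

Two active rules belong to the same \emph{group} if they are linked by a chain of active rules with intersecting windows. A \emph{block} is the union of the windows in a group, or a single vertex that lies in no active window. The blocks are connected and partition $V$. For $X\subseteq V$, let $X^*$ be the union of the blocks that meet $X$.

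Suppose that each window meets at most $\Delta$ windows, and put $s_0=1/(2\Delta)$. For $s\le s_0$, comparison with a subcritical branching process shows that the block of each vertex has finite expected size.

\begin{claim}\label{claim:extract}
Let $Z_1,Z_2$ be connected unions of blocks, containing rays at distance more than $516$ from each other. Suppose that they lie in different clusters of $G[\omega\cup Z_1\cup Z_2]$, and that some path of $G(\omega,\alpha)$ meets both. Then there is a wide witness.
\end{claim}
\begin{proof}
Take a minimal subpath from $Z_1$ to $Z_2$. For each of its interior vertices outside $\omega$, and for each of its edges outside $E$, choose an active rule that supplies it. Let $\alpha'$ be this finite set of rules.

The window of a chosen rule lies in one block. This block contains an interior vertex of the subpath, since the two ends are in different blocks. So the window avoids $Z_1\cup Z_2$, and opening $Z_1\cup Z_2$ does not change the output of the rule. Hence $\omega\cup Z_1\cup Z_2$, $\alpha'$ and the two rays form a wide witness.
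\end{proof}

Now suppose that $(p,s)$ percolates for some $p<p_c$ and $s\le s_0$. We will find a wide witness. By Theorem~\ref{thm:switch}, this shows that the enhancement is separable.

Fix a doubly infinite geodesic $\pi$, and let
\[
Z_m^\pm=\Big(\bigcup_{i\ge m}B(\pi(\pm i),516)\Big)^*.
\]
Let $H(x)$ consist of $B(x,516)^*$ and all clusters of $G[\omega]$ that touch it. This is a connected set containing $x$. Its expected size is finite, because $\omega$ and $\alpha$ are independent and $\chi(p)<\infty$. Its size has one of finitely many laws. By the Borel--Cantelli lemma, almost surely $|H(\pi(i))|\le|i|/3$ for all large $|i|$.

Fix a configuration in which this holds, all blocks and all clusters of $G[\omega]$ are finite, and $G(\omega,\alpha)$ contains an infinite self-avoiding path $\gamma$.

\paragraph{Case 1: $\gamma$ meets both $Z_m^+$ and $Z_m^-$ for every $m$.} For large $m$ and $i,j\ge m$, the sets $H(\pi(i))$ and $H(\pi(-j))$ are at distance at least $2(i+j)/3>1$. So $Z_m^+$ and $Z_m^-$ lie in different clusters of $G[\omega\cup Z_m^+\cup Z_m^-]$. Claim~\ref{claim:extract} applies.

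\paragraph{Case 2: $\gamma$ avoids one of these sets, say $Z_m^+$.} Then $\gamma^*$ is at distance more than $516$ from the ray $\rho=\{\pi(i):i\ge m\}$. Replace $\omega$ by $\omega\cap\gamma^*$, and keep only the active rules whose windows lie in $\gamma^*$. The path $\gamma$ is still present, and every block outside $\gamma^*$ is now a single vertex.

Let $P$ be a finite path in $G$ from $\rho$ to $\gamma$, and put $Z_1=\rho\cup P^*$. Since $\rho$ does not touch $\omega$, the cluster of $Z_1$ in $G[\omega\cup Z_1]$ consists of $\rho$ and a finite set. Choose a tail $\gamma_1$ of $\gamma$ so late that $Z_2=\gamma_1^*$ does not touch this finite set.

Consecutive vertices of $\gamma$ are adjacent in $G$ or lie in the same block. So $Z_2$ is connected and infinite, and it contains a ray. The sets $Z_1$ and $Z_2$ lie in different clusters of $G[\omega\cup Z_1\cup Z_2]$, and $\gamma$ meets both. Claim~\ref{claim:extract} applies again. \qed

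\section{Conclusion}

We characterized the enhancements that lower the critical probability at every density on one-ended unimodular quasi-transitive graphs. Two cases remain.

First, for site percolation on nonunimodular graphs, our proof of Theorem~\ref{thm:main}(a) is conditional on (H). What is needed is the site analogue of Hutchcroft's theorem~\cite{Hut}.

Second, we have not treated graphs with infinitely many ends. There, the arms of a pivotal vertex may lead to ends that cannot be linked locally to the rays of a witness. We do not know what the correct criterion is in that setting.

\appendix

\section{Unimodular Graphs Satisfy (H)}\label{app:H}

For nonamenable unimodular quasi-transitive graphs, critical site percolation has no infinite cluster by~\cite{BLPS}. So assume that $G$ is amenable and has growth rate $g=\lim_n|B(o,n)|^{1/n}>1$. We follow~\cite{Hut}.

Let $t_p(n)=\min\{\Pr_p[x\leftrightarrow y]:d(x,y)\le n\}$. The Harris inequality gives $t_p(kn)\ge t_p(n)^k$. For $p<p_c$, it follows that
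\[
t_p(n)^k\,|B(o,kn)|\le\chi(p)<\infty\qquad\text{for all }k.
\]
Hence $t_p(n)\le g^{-n}$. Each connection probability is a supremum of increasing polynomials in $p$, and so it is left-continuous. The minimum ranges over finitely many orbits of pairs. Therefore $t_{p_c}(n)\le g^{-n}$ as well.

On an amenable quasi-transitive graph there is at most one infinite cluster~\cite{BK,HJ}. If one existed at $p_c$, the Harris inequality would give $t_{p_c}(n)\ge\min_x\Pr_{p_c}[x\leftrightarrow\infty]^2>0$ for all $n$. This is a contradiction.

\section{Proofs of Theorem~\ref{thm:bond} and Corollary~\ref{cor:cayley}}

\begin{proof}[Proof of Theorem~\ref{thm:bond}]
Bond percolation on $G$ is site percolation on the line graph of $G$, which is again one-ended and quasi-transitive. The line graph satisfies (H), because critical bond percolation has no infinite cluster on any quasi-transitive graph of exponential growth~\cite{Hut}. So it suffices to show that an essential enhancement is separable.

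Let $\omega\subseteq E$ contain no doubly infinite path, and suppose that activating the rule $a$ creates such a path $P$. Choose a finite vertex set $X$ that contains the ends of all edges in $W_a$ and meets $P$ in a subpath, with ends $u_1$ and $u_2$. The two tails of $P$ starting at $u_1,u_2$ lie in $\omega$. They lie in different clusters of $\omega$, since otherwise $\omega$ would contain a doubly infinite path.

Let $\pi$ be a doubly infinite geodesic, and choose a ball $B(\pi(0),r)\supseteq X$. As in Lemma~\ref{lem:link}, join each tail of $P$ to each of the rays $\{\pi(\pm j):j>r\}$ by two disjoint paths outside this ball. For large $M$, consider the graph induced on
\[
\big(B(\pi(0),M-1)\setminus X\big)\cup\{u_1,u_2,\pi(M),\pi(-M)\}.
\]
No single vertex of this graph meets all paths from $\{u_1,u_2\}$ to $\{\pi(M),\pi(-M)\}$. By Menger's theorem there are two vertex-disjoint such paths. Continuing them along $\pi$ gives disjoint diverging rays that meet $X$ only at $u_1$ and $u_2$.

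Let $\omega'$ consist of these rays and the edges of $\omega$ with both ends in $X$. It agrees with $\omega$ on $W_a$. The rays lie in different clusters of $\omega'$, and the rule $a$ joins them. This is the required witness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
Let $G_1\subseteq G_2$ be Cayley graphs of the group. For each edge of $G_2$ that is not in $G_1$, take the rule that adds this edge when both of its ends are open. At $s=1$, the enhanced graph is $G_2[\omega]$. By Theorem~\ref{thm:main}, it is enough to find a new edge whose ends start two diverging rays of $G_1$ that do not touch in $G_1$.

(a) Let $S$ be the symmetric generating set of $G_1$, and let $t\notin S\cup\{1\}$ be a new generator. Replacing $t$ by its inverse if necessary, assume that $t>1$. Let $g=\max S$, so that $g>1$. Consider the rays $(g^{-i})_{i\ge0}$ and $(tg^j)_{j\ge0}$. The distance between $g^{-i}$ and $tg^j$ is the word length of $g^itg^j$.

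A product of at most $k$ generators is at most $g^k$, whereas $g^itg^j>g^{i+j}$. So this length is at least $i+j+1$. When $i=j=0$, it is at least $2$ by the choice of $t$. Hence the rays diverge and do not touch.

(b) Let $G_1$ and $G_2$ be the graphs of ranges $k$ and $k+1$, and let $\pi$ be a doubly infinite geodesic of $G$. The rays $(\pi(-ik))_{i\ge0}$ and $(\pi(k+1+jk))_{j\ge0}$ of $G_1$ diverge and do not touch. Their first vertices are joined by an edge of $G_2$.
\end{proof}

\end{document}
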